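# Tuples of values of Euler's function

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Call an integer a *totient* if it lies in the image of Euler's function $\phi$. The congruences that a single totient can satisfy are known. Dence and Pomerance [DP] showed that multiples of 4 meet no obstruction, and Ford, Konyagin and Pomerance [FKP] settled the classes inside $2 \pmod 4$. The next question is whether several linear forms can be totients at once. Deshouillers, Eyyunni and Gun [DEG] proved

**Theorem A.** *Assume Dickson's prime $k$-tuples conjecture. Then there are arbitrarily long runs of consecutive multiples of 4 that are all totients.*

With [FKP], this would give the totients upper Banach density $1/4$, and [DEG] asks for an unconditional proof that the density is positive. For two forms, Ford and Konyagin [FK] showed that some positive number not exceeding 154 is infinitely often a difference of totients. They reached the differences 4 and 8 only under unproved hypotheses.

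We prove a $k$-tuples theorem for totients unconditionally. Take any $k$ pairwise non-proportional integer linear forms with positive leading coefficients. Suppose that at some integer their values are all divisible by 4 and none is $20\pmod{24}$. Then the forms are simultaneously totients infinitely often. If those values are divisible by 16, this happens for at least
$$
x/(\log x)^{k+o(1)}
$$
integers up to $x$. Since there are $x/(\log x)^{1+o(1)}$ totients up to $x$ (Erdős [E]), this is the exponent predicted by the Hardy–Littlewood heuristic. In particular, the totients contain arbitrarily long progressions with difference 8, and their upper Banach density is at least $5/24$. The full statement is Theorem 3.

The proof has three stages. Section 3 shows that primes $at+1$, with $a$ of the size of a power of $\log t$, occur as expected for almost all $t$. Section 4 deduces that almost all integers with a certain pattern of small prime factors are totients. These integers are nearly as numerous as all totients, and Section 5 counts $k$-tuples of them by a sieve.

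Section 3 follows the strategy of OpenAI's Type II estimate [O], which has precedents in [HeR] and [P]. The determinant equation, its dilation by common factors, the random lines modulo primes and the treatment of the arcs come from [O]. We replace the moment expansion there by a matrix concentration inequality, and obtain the arbitrary coefficients that we need. For other refinements of [O], see [L] and [TC]. No result of these papers is assumed. The pattern of prime factors in Section 4 is suggested by the work of Maier and Pomerance [MP] and Ford [F].

## 2. Preliminary results

Throughout, $x$ is large, $L=\log x$, $p$ is a prime and $e(\theta)=e^{2\pi i\theta}$. We write $\mathbb E$ for an average or expectation and $\|G\|$ for the operator norm of a matrix. Recall Schur's test: $\|G\|^2$ is at most the largest absolute row sum times the largest absolute column sum. Classical estimates quoted by name may be found in [IK].

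We begin with the fundamental lemma of the sieve [HR, Theorem 2.5].

**Lemma 1.** *For each $p\le z$, remove $k_p\le\min(k,p-1)$ residue classes modulo $p$ from an interval of length $Y=z^s$, $s\ge1$. The number of integers remaining is*
$$
Y\prod_{p\le z}(1-k_p/p)\left(1+O_k\big(e^{-s}+e^{-\sqrt{\log Y}}\big)\right).
$$

The next lemma is a standard consequence of Siegel's theorem and the Vinogradov–Korobov zero-free region.

**Lemma 2.** *Fix $c>0$. If $\exp((\log X)^{3/4})\le Y\le X^3$, $q\le(\log X)^c$ and $|t|\le X^3$, then, summing over the $n\le Y$ in any residue class modulo $q$,*
$$
\sum\mu(n)n^{it}\ll \frac{Y}{(\log X)^{c}},\qquad \sum\Lambda(n)n^{it}\ll \frac{Y}{(\log X)^{c}}+\frac{Y}{1+|t|}.
$$

We also need a bound for random submatrices, in the spirit of [RV].

**Lemma 3.** *Let $G$ have at most $n$ rows and at most $n$ columns. Partition the rows into blocks and these blocks into families, and do the same for the columns. From each family independently choose at most one block, no block having probability more than $1/P$. Let $T$ be the resulting submatrix.*

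*Suppose that $\|G\|\le P\sigma$, that each row block and each column block has norm at most $\sqrt P\sigma$, and that each intersection of a row block with a column block has norm at most $\sigma$. Then $\Pr(\|T\|>s\sigma)\le3n^22^{-s}$ for $s\ge6$.*

*Proof.* We use the matrix Chernoff inequality [T, Corollary 5.2] in the following form. Suppose that independent positive semidefinite matrices of order at most $n$ have norms at most $v$, and that the expectation of their sum has norm at most $v$. Then their sum has norm greater than $sv$ with probability at most $n2^{-s}$.

Let $\Pi$ be the projection onto the chosen columns. Then $G\Pi G^*$ is such a sum, with one term for each family and $v=P\sigma^2$. If $G$ is replaced by a row block, we may take $v=\sigma^2$. So, outside an event of probability $(n+1)n2^{-s}$, the matrix $G\Pi$ has squared norm at most $sP\sigma^2$ and its row blocks have squared norm at most $s\sigma^2$. Now choose the rows and apply the inequality with $v=s\sigma^2$. ∎

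## 3. A bilinear result

Fix an integer $C\ge100$, on which the constants in this section may depend. Put
$$
K=40C,\quad R=L^{2C},\quad B=R^K,\quad Q=B^5,\quad P=Q^{1000},\quad A=BP.
$$
Let $\mathcal B$ be the set of products of $K$ distinct primes from $(R,2R]$, and let
$$
\mathcal A=\{pb:\ P<p\le2P,\ b\in\mathcal B\}.
$$
Then $\mathcal A\subset(A,2^{K+1}A]$, $|\mathcal B|\le B$ and $|\mathcal A|\ge A/L$. Put $z^*=\exp(L^{1/10})$. Let $\Lambda^*(n)=\prod_{p\le z^*}(1-1/p)^{-1}$ if $n$ has no prime factor $\le z^*$, and let $\Lambda^*(n)=0$ otherwise.

**Theorem 1.** *If $L^{1/2}\le\log X\le2L$ and $-1\le\gamma_a\le1$, then*
$$
\sum_{t\le X}\big|\mathbb E_{a\in\mathcal A}\,\gamma_a(\Lambda-\Lambda^*)(at+1)\big|^2\ll XL^{-C}.
$$

Put $U=\exp((\log X)^{3/4})$, so that $U\ge\exp(L^{3/8})$. A subscript $>U$ restricts a function to arguments exceeding $U$.

**Lemma 4.** *Let $U\le M\le N$ and $MN\le X^2$. Let $\alpha$ and $\beta$ be the restrictions to $(M,2M]$ and $(N,2N]$ of the functions $\mu_{>U}$ and $\Lambda_{>U}*1$, taken in either order. Then*
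$$
\sum_{t\ge1}\big|\mathbb E_{a\in\mathcal A}\,\gamma_a(\alpha*\beta)(at+1)\big|^2\ll MNA^{-1}L^{-C-4}.
$$

*Deduction of Theorem 1.* Write $S_f(t)=\mathbb E_a\gamma_af(at+1)$ for $t\le X$, and $E=\Lambda-\Lambda^*$. Vaughan's identity gives $\Lambda=\Lambda_1+\Lambda_2$, where $\Lambda_2=\mu_{>U}*\Lambda_{>U}*1$ and, for $n>U$,
$$
\Lambda_1(n)=\sum_{d\mid n,\ d\le U^2}(\lambda_d\log n+\lambda_d'),\qquad \lambda_d,\lambda_d'\ll L.
$$
Lemma 4 and a dyadic decomposition give $\sum S_{\Lambda_2}^2\ll XL^{-C}$. By Cauchy's inequality it remains to show that $\sum S_ES_{\Lambda_1-\Lambda^*}\ll XL^{-C}$.

An upper bound sieve of level $U^2$ replaces $\Lambda^*$ by a divisor sum of the same shape as $\Lambda_1$, with mean error $O(\exp(-L^{1/4}))$. Expand the two averages over $a$ and $a'$. The terms $a=a'$ are negligible. By partial summation it suffices to prove, for $a\ne a'$, that
$$
\sum_{d\le U^2}\ \max_{Y\le X}\Big|\sum_{t\le Y,\ d\mid a't+1}E(at+1)\Big|\ll XL^{-2C}.
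$$
In a nonempty inner sum, $at+1$ runs over a class modulo $ad$. If this class is not reduced, its members are divisible by a prime factor of $a-a'$. That prime is less than $z^*$, so the sum is $O(L)$. For reduced classes the bound follows from the Bombieri–Vinogradov theorem and Lemma 1, whose main terms agree up to a factor $1+O(L/z^*)$. ∎

We now prepare the proof of Lemma 4. Expand the square, writing $a=pb$ and $a'=p'b'$. Note that $\alpha_m\beta_n\ll L$. The pairs with $(a,a')>1$ form a proportion $O(L/R)$ of all pairs. They may be discarded, since $\sum_{t\ll MN/A}\tau(at+1)^2\ll MNL^3/A$ by Shiu's theorem [S]. By averaging over the partitions of the primes in $(P,2P]$ into two sets $\mathcal P,\mathcal P'$, we may also suppose that $p\in\mathcal P$ and $p'\in\mathcal P'$.

For coprime $a,a'$, the equations $m'n=at+1$ and $mn'=a't+1$ hold for some $t$ exactly when
$$
\Delta:=amn'-a'm'n-a+a'
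$$
vanishes. In that case $v=\log(am/n)-\log(a'm'/n')$ satisfies $|v|\le\delta_0=2^{K+1}/(MN)$. Put $\chi_\delta(v)=\max(0,1-|v|/\delta)$. Since $2\chi_{2\delta_0}-\chi_{\delta_0}=1$ on $[-\delta_0,\delta_0]$, it suffices to bound, for $\delta\in\{\delta_0,2\delta_0\}$,
$$
\Sigma=|\mathcal A|^{-2}\sum_{\substack{p\in\mathcal P,\ p'\in\mathcal P'\\(b,b')=1}}\gamma_a\gamma_{a'}\sum_{m,n,m',n'}\alpha_m\beta_n\alpha_{m'}\beta_{n'}\,\chi_\delta(v)\int_0^1e(\theta\Delta)\,d\theta .
$$
Let $\mathfrak M$ be the set of $\theta\in[0,1]$ within $Q/P$ of a fraction with denominator at most $Q^2$, and let $\mathfrak m$ be its complement. Split $\Sigma=\Sigma_{\mathfrak M}+\Sigma_{\mathfrak m}$ accordingly. We have $|\mathfrak M|\ll Q^5/P$, so
$$
\kappa(\Delta):=\int_{\mathfrak m}e(\theta\Delta)\,d\theta=1_{\Delta=0}+O(Q^5/P). \tag{1}
$$

**Lemma 5.** *We have $\Sigma_{\mathfrak M}\ll MN/(AQ)$.*

*Proof.* We use the method of Matomäki and Radziwiłł [MR]. Fix $b$ and $\theta=c/q+\eta$, with $q\le Q^2$ and $|\eta|\le Q/P$. For coefficients $|c_p|\le1$, $P<p\le 2P$, put
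$$
S(y)=\mathbb E_p\,c_p\sum_{y<\log(pbmn)\le y+\delta}\alpha_m\beta_n\,e(\theta pbmn).
$$
Since $\delta\chi_\delta(v)$ is the length of $[0,\delta]\cap[v,v+\delta]$, Cauchy's inequality reduces the lemma to the bound $\delta^{-1}\int|S(y)|^2dy\ll MNQ^{-10}$.

Partial summation removes $e(\eta pbmn)$. It costs a factor $O(Q^2)$ in the $L^2$ norm and replaces the window length $\delta$ by some length at most $\delta$. Fixing $m,n$ modulo $q$ costs a further factor $Q^4$ and lets us absorb $e(cpbmn/q)$ into $c_p$. With $m,n$ so restricted, put
$$
D_0(t)=\mathbb E_pc_pp^{it},\quad D_1(t)=\frac1M\sum\alpha_mm^{it},\quad D_2(t)=\frac1N\sum\beta_nn^{it}.
$$
By Plancherel's theorem it is enough to show that
$$
\int|D_0D_1D_2|^2\min(1,MN/|t|)^2\,dt\ll Q^{-25}.
$$

The mean value theorem gives $\int_{-Y}^Y|D_1D_2|^2\ll(1+Y/(MN))L^5$. This disposes of the range $|t|>T=MNQ^{30}$ and of the set where $|D_0|\le Q^{-15}$. The rest of the integral is $\ll\sum_{t\in\mathcal T}|D_1D_2|^2$, for a 1-spaced set $\mathcal T\subset[-T,T]$ on which $|D_0|\ge Q^{-15}$.

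Apply the discrete mean value theorem to $D_0^j$ with $j=\lceil\log T/\log P\rceil$. It gives $|\mathcal T|Q^{-30j}\ll L\,(O(j\log P))^j$. Hence $|\mathcal T|\le Q^{31j}\le T^{1/25}$. For $|t|\le2T$, van der Corput's method gives
$$
\sum_{N<n\le2N}n^{it}\ll \frac{N}{1+|t|}+N^{1/2}T^{1/6}L .
$$
Since $N\ge T^{1/2-o(1)}$, the Halász–Montgomery inequality yields $\sum_{\mathcal T}|D_2|^2\ll L^3$.

For $Q^{20}\le|t|\le T$, Lemma 2 gives $D_1\ll LQ^{-20}$; in the case of $\Lambda_{>U}*1$, sum first over the argument of $\Lambda$. For $|t|<Q^{20}$, the polynomial with Möbius coefficients is $O(Q^{-100})$ and the other is $O(L)$. Both ranges contribute acceptably. ∎

For the minor arcs we introduce a family of matrices. Put $J=\lfloor L^{1/10}\rfloor$ and $Z=\exp(L^{1/9})$. Let $\mathcal D$ be the set of products of $J$ distinct primes from $(R,2R]$; its members have size $Z^{o(1)}$. Call $D,D'\in\mathcal D$ *adjacent* if $b=D/(D,D')$ and $b'=D'/(D,D')$ lie in $\mathcal B$. Each $D$ has at most $J^KB\le B^2$ neighbours.

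Let $\mathcal C$ be a closed parallelogram centred at the origin, and let $\omega\in\mathbb Z^2$. Put $\Gamma_D=\{z\in\mathbb Z^2:\omega\cdot z\equiv0 \pmod D\}$. Call $D\in\mathcal D$ *regular* if
$$
[\mathbb Z^2:\Gamma_D]=D,\qquad 1\le\frac{\operatorname{area}\mathcal C}{DP}\le2^{K+10},\qquad \Gamma_D\cap P^{-3/4}\mathcal C=\{0\}.
$$

Define a matrix $G$ as follows. Its rows are the triples $(D,p,z)$ with $D$ regular, $p\in\mathcal P$ and $0\ne z\in\Gamma_D\cap\mathcal C$. Its columns are the similar triples $(D',p',z')$ with $p'\in\mathcal P'$. The entry is zero unless $D,D'$ are adjacent, and then it is
$$
\gamma_{pb}\gamma_{p'b'}\,\kappa\big(h(z,z')-pb+p'b'\big),\qquad h(z,z')=\frac{\det(z,z')}{(D,D')}\in\mathbb Z .
$$
Let $T(\mathcal C,\omega)$ be the submatrix formed by the rows with $\omega\cdot z\equiv0$ and $\omega\not\equiv0\pmod p$, and the columns satisfying the corresponding conditions modulo $p'$.

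**Lemma 6.** *Let $Y\ge U$. All but $O(Y^2Z^{-20})$ integer vectors $\omega\in[0,Y]^2$ satisfy $\|T(\mathcal C,\omega)\|\ll LJ^{K/2}$ for every $\mathcal C\subset[-Z,Z]^2$.*

*Proof.* In a row of $G$ we have $z\not\equiv0\pmod p$, since otherwise $z/p$ would contradict regularity. Let a block consist of the rows with a given $p$ for which $z$ lies on a given line through the origin modulo $p$. Let a family consist of the blocks with a given $p$. Treat the columns likewise. We first verify the hypotheses of Lemma 3 with $\sigma\ll J^{K/2}$.

Let $D$ be regular, and let $1/I_1,1/I_2$ be the successive minima of $\Gamma_D$ with respect to $\mathcal C$. By Minkowski's theorem, $I_1I_2\asymp P$ and $P^{1/4}\ll I_j\ll P^{3/4}$. There is a basis $e_1,e_2$ with $e_j\in I_j^{-1}\mathcal C$, and every point of $\Gamma_D\cap\mathcal C$ is $i_1e_1+i_2e_2$ with $i_j\ll I_j$. So there are $O(P)$ such points, and $O(P^{3/4})$ of them lie on any line modulo $p$.

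*The whole matrix.* Fix adjacent regular $D,D'$ and put $h_{jk}=h(e_j,e_k')$. Then $h_{jk}\ll BP/(I_jI_k')$. One of $h_{11}h_{22}$ and $h_{12}h_{21}$ is nonzero, and $I_1I_2I_1'I_2'\asymp P^2$. So for some $j,k$ we have $I_jI_k'\gg P$ and $0<|h_{jk}|\ll B$.

Let $\theta\in\mathfrak m$. Choose a reduced fraction with $|\theta h_{jk}-c/q|\le Q/(qP)$ and $q\le P/Q$. Then $q>Q$, as $\theta\notin\mathfrak M$. By Vinogradov's bilinear estimate, the matrix $(e(\theta h_{jk}ii'))$, with $i\ll I_j$ and $i'\ll I_k'$, has squared norm
$$
\ll(I_jI_k'/q+I_j+I_k'+q)L\ll I_jI_k'L/Q .
$$
Summing over the other two coordinates by Cauchy's inequality, we find that $(e(\theta h(z,z')))_{z,z'}$ has norm $O(P\sqrt{L/Q})$. Now insert the integral (1) and apply Parseval's identity to the sums over $p$ and $p'$. This gives the same bound for the part of $G$ belonging to $D,D'$. Hence $\|G\|\ll B^2P\sqrt{L/Q}\ll P$.

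*The blocks.* By Schur's test, the error term in (1) contributes $O(Q^5B^2P^{3/8})=O(\sqrt P)$ to the norm of a block, and $O(Q^5B^2P^{-1/4})=O(1)$ to the norm of an intersection. The main term is supported on the entries with
$$
\det(z,z')=Dp-D'p'. \tag{2}
$$

Fix a row and $D'$. Then $z'$ determines $p'$ in (2). Also $h(z,z')\equiv pb\pmod{b'}$, and $pb$ is a unit modulo $b'$. So the coordinates of $z'$ lie in at most $b'$ of the $b'^2$ classes modulo $b'$, which leaves $O(P/B)$ choices. Thus each row contains $O(J^KP)$ entries satisfying (2).

We claim that a row has at most one such entry in each column block. Suppose that $(D',p',z')$ and $(D'',p',z'')$ are two. Then
$$
\det(z,z')\equiv\det(z,z'')\equiv Dp\not\equiv0\pmod{p'}.
$$
As $z'$ and $z''$ lie on one line modulo $p'$, they are congruent modulo $p'$. The vector
$$
\frac{D}{(D,D')}\cdot\frac{D}{(D,D'')}\cdot\frac{z'-z''}{p'}
$$
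lies in $\Gamma_D\cap O(B^2/P)\mathcal C$, so it is zero. Thus $z'=z''$, and (2) gives $D'=D''$.

The same statements hold with rows and columns exchanged. By Schur's test, blocks have norm $O(\sqrt{J^KP})$ and intersections have norm $O(1)$, as required.

*Averaging over $\omega$.* Fix $\mathcal C$. First let $\omega$ be uniformly distributed modulo the product of the primes in $(R,2R]\cup(P,2P]$. Its residues modulo the primes in $(R,2R]$ determine $G$. Its other residues then choose blocks as in Lemma 3. Apply that lemma with $s=L$, and use $\|T\|\ll P$ on the exceptional event. With $j=\lfloor L^{1/8}\rfloor$ we obtain
$$
\mathbb E\operatorname{tr}(TT^*)^j\ll Z(L\sigma)^{2j}. \tag{3}
$$

Extend $T$ by zeros to all triples with $z\in[-Z,Z]^2$. The trace is then a sum of at most $Z^{8j}$ functions of $\omega$, each bounded by 1 and periodic modulo an integer at most $Z^{2j}$. Since $Z^{10j}=o(U)$, the bound (3) also holds for the average over $\omega\in[0,Y]^2$. So $\|T\|>2L\sigma$ for a proportion $O(Z4^{-j})$ of these $\omega$.

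Finally, $T$ depends on $\mathcal C$ only through $\mathcal C\cap\mathbb Z^2$, $P^{-3/4}\mathcal C\cap\mathbb Z^2$ and the range of $D$ allowed by the area. Half-planes cut only $Z^{O(1)}$ different subsets from $\mathbb Z^2\cap[-Z,Z]^2$, so there are $Z^{O(1)}$ possibilities. As $4^j$ exceeds every fixed power of $Z$, the lemma follows. ∎

Call $(p,m,n)$ *exceptional* if there is a nonzero $(y_1,y_2)\in\mathbb Z^2$ with
$$
|y_2|\le2NP^{-3/4},\qquad |y_1n-y_2pm|\le2^{K+10}P^{1/4}.
$$

**Lemma 7.** *The terms of $\Sigma_{\mathfrak m}$ in which $(p,m,n)$ or $(p',m',n')$ is exceptional have total absolute value $O(MN/(AQ))$.*

*Proof.* By symmetry, suppose that $(p,m,n)$ is exceptional. Put $j=y_1n-y_2pm$. Clearly $y_1y_2\ne0$. Counting according to $j$ and $s=|y_2|pm$, we see that the number of exceptional triples is
$$
\ll\sum_{|j|\ll P^{1/4}}\ \sum_{PM<s\ll P^{1/4}MN}\tau_3(s)\tau(s+j)\ll P^{1/2}MNL^6 .
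$$
Fix such a triple, its vector $(y_1,y_2)$, and $b$. Put $h=amn'-a'm'n$, so that $h\ll A$ in every nonzero term. A nonzero integer of size $x^{O(1)}$ has $O(BL)$ divisors in $\mathcal A$.

Each value of $h$ is a multiple of $(am,n)$ and allows $O((am,n))$ pairs $(a'm',n')$. So the error term in (1), summed over $a',m',n'$, is $O(Q^6(1+(am,n)/P))$.

Now suppose $\Delta=0$, so that $h=a-a'\ne0$. With $j'=y_1bn'-y_2a'm'$ we have the identities
$$
hy_2=j'n-jbn',\qquad hy_1=j'pm-ja'm'.
$$
The first gives $j'\ll BP^{1/4}$. The second gives $p(by_1-j'm)=a'(y_1-jm')$. If both sides vanished, we would have $j\ne0$ and $m\mid bjm'$. Then $(m,m')\ge m/|bj|>|h|$, although $(m,m')$ divides $h$. So $a'$ divides the nonzero integer $by_1-j'm$, and there are $O(B^2LP^{1/4})$ choices for $a'$. Given $a'$, the number $m'$ is determined modulo $am/(am,a'n)\ge am/|h|\gg M$. This leaves $O(1)$ pairs $(m',n')$.

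Since $\sum_{m,n}(am,n)\ll MNL$, the total is $O(MNA^{-1}L^{10}Q^6P^{-1/4})$. ∎

*Proof of Lemma 4.* It remains to bound $\Sigma_{\mathfrak m}$. Each coprime pair $b,b'$ arises from the same number $n_0\asymp|\mathcal D|J^K/|\mathcal B|$ of adjacent pairs $D,D'$. For $\xi>0$, let $\mathcal V_\xi$ be the set of $(D,p,m,n)$ with $\xi\le Dpm/n\le\xi e^\delta$. Then
$$
\Sigma_{\mathfrak m}=\frac1{|\mathcal A|^2n_0\delta}\int_0^\infty\sum\gamma_a\gamma_{a'}\kappa(\Delta)\,\alpha_m\beta_n\alpha_{m'}\beta_{n'}\,\frac{d\xi}{\xi}, \tag{4}
$$
where the sum is over pairs in $\mathcal V_\xi$ with $D,D'$ adjacent, $p\in\mathcal P$ and $p'\in\mathcal P'$.

Take $\omega=(1,0)$ and
$$
\mathcal C_\xi=\{(u,v):\ |v|\le2N,\ |u-\xi v|\le4\delta\xi N\}.
$$
For a member of $\mathcal V_\xi$, the point $z=(Dpm,n)$ lies in $\Gamma_D\cap\mathcal C_\xi$, and the first two conditions for regularity hold. If the third fails at a point $(Dy_1,y_2)$, then $(p,m,n)$ is exceptional. By Lemma 7 we may therefore keep only regular $D,D'$. The sum in (4) is now a bilinear form in a submatrix of $T(\mathcal C_\xi,(1,0))$.

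Suppose this sum is nonempty, and take one of its points $z=d\,(u,v)$, with $u,v$ coprime. Regularity, applied to $D(u,v)$, gives $d<DP$. Hence $M<u\le MZ$. Choose
$$
g=\begin{pmatrix}u&u_1\\ v&v_1\end{pmatrix}\in SL_2(\mathbb Z),\qquad 0\le u_1<u.
$$
A point of $\mathcal C_\xi$ has first coordinate $O(DPM)$, and its determinant with $(u,v)$ is $O(DP)$. So $g^{-1}\mathcal C_\xi\subset[-Z,Z]^2$. Up to relabelling, our matrix is $T(g^{-1}\mathcal C_\xi,(u,u_1))$.

Apply Lemma 6 with $Y=MZ$. A vector $(u,u_1)$ determines $v$ modulo $u$, and so allows $O(N/M)$ values of $v$. Each of these confines $\log\xi$ to an interval of length $\delta$. Thus the bound of Lemma 6 fails only for a set of $\log\xi$ of measure $O(\delta MNZ^{-18})$. On that set the sum in (4) is trivially $O(L^2Z^2)$, so the contribution is negligible.

Each quadruple lies in $\mathcal V_\xi$ for a set of $\log\xi$ of measure $\delta$. So the remaining $\xi$ contribute
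$$
\ll\frac{LJ^{K/2}}{|\mathcal A|^2n_0}\sum_{D,p,m,n}|\alpha_m\beta_n|^2\ll\frac{MNL^3}{|\mathcal A|J^{K/2}}\ll\frac{MN}{A}L^{4-2C}. \qquad ∎
$$

## 4. An almost-all result

We construct a random integer $m$ such that $2^lm$ is almost always a product of $l$ shifted primes. From Section 3 we keep only $C,R,P,\mathcal A,z^*$ and $\Lambda^*$.

Fix $l\in\{2,3\}$, a small $\beta>0$, and large integers $H$ and $w$. Let $W$ be an integer whose prime factors are exactly the primes $\le w$. Let $h$ satisfy $2^lh\not\equiv2\pmod3$. There are residues $\tau_1,\dots,\tau_l$ modulo $W$ with
$$
\tau_1\cdots\tau_l\equiv h,\qquad (2\tau_j+1,W)=1\quad(j\le l),\qquad (\tau_j,W)=1\quad(j<l).
$$
Indeed, for $j<l$ take $\tau_j\equiv5\pmod6$. Modulo each larger prime take $\tau_1\not\equiv0,-1/2,-2h$, and also $\tau_2\equiv1$ if $l=3$. Then solve for $\tau_l$.

Put $\alpha=1-3\beta$ if $l=2$, and $\alpha=1/(3\log3-2)=0.7717\ldots$ if $l=3$. Define
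$$
y_j=\exp(L^{\alpha+j\beta})\quad(0\le j<l),\qquad y_l=x,\qquad r=\Big\lceil\frac{1+(l-1)\alpha+4\beta}{\log l}\log L\Big\rceil .
$$
Then $r\le3\log L$. Put $\eta=1/\log L$. Let $\mathcal A'$ consist of those $a\in\mathcal A$ whose prime factors are all $\equiv1\pmod W$ and lie in $(R,(1+\eta)R]\cup(P,(1+\eta)P]$. By the prime number theorem for progressions, $|\mathcal A'|=|\mathcal A|L^{-o(1)}$. An *atom* is a uniformly random element of $\mathcal A'$.

Make the following random choices.

1. Choose independent atoms $a_{j,i}$, for $j$ modulo $l$ and $1\le i\le H$.
2. Independently choose primes $q_1,\dots,q_r$ from $(\exp(L^\beta),y_0]$, with probability proportional to $1/q$. For a map $\pi:\{1,\dots,r\}\to\{1,\dots,l\}$ put $g_j(\pi)=\prod_{\pi(n)=j}q_n$. Using only the residues of the $q_n$ modulo $W$, select a set $\Pi$ of at least $l^r/W^3$ maps on which each $g_j(\pi)$ is constant modulo $W$.
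3. Given these residues, independently choose $u_1,\dots,u_l$, with probability proportional to $1/u_j$, subject to $u_jg_j(\pi)\equiv\tau_j\pmod W$ for $\pi\in\Pi$. For $j<l$, require that $u_j\in(y_j^{1/2},y_j]$ have no prime factor in $(w,y_{j-1}]$. Require that $u_l\in(x^{1/2},x^2]$ have no prime factor in $(R,y_{l-1}]$.

Let $m$ be the product of all the chosen numbers, and let $d=m/u_l$. Then $m\equiv h\pmod W$ and $d\le x^{o(1)}$. For $\pi\in\Pi$ and $i\le H$ put
$$
t_j(\pi,i)=u_j\,g_j(\pi)\,a_{j-1,i}\prod_{i'\ne i}a_{j,i'} .
$$
Then $t_1\cdots t_l=m$ and $t_j\equiv\tau_j\pmod W$. The $t_j$ are distinct, since $\log t_j\asymp\log y_j$.

Let $F(n)=(\phi(W)/W)\log(2n+1)$ if $2n+1$ is prime, and $F(n)=0$ otherwise. Put
$$
\rho=\frac1{H|\Pi|}\sum_{\pi\in\Pi}\sum_{i\le H}\prod_{j\le l}F(t_j(\pi,i)).
$$
If $\rho>0$, there are distinct odd primes $p_j=2t_j+1$ with
$$
2^lm=\phi(p_1\cdots p_l),\qquad 2^{l+1}m=\phi(4p_1\cdots p_l). \tag{5}
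$$

**Theorem 2.** *Let $\varepsilon>0$. Suppose that $H,w$ are large enough in terms of $\varepsilon$, and that $C$ is large enough in terms of $W$. Fix $C_1>1$ and put $\mathcal I=(x/C_1,C_1x]$. Then, for all large $x$,*
$$
\mathbb E\big((\rho-1)^2\mid m\in\mathcal I\big)\le\varepsilon .
$$

Let $s$ be a large constant. Take $H\ge e^s+2$, and take $w$ large in terms of $s$. The implied constants in Lemmas 8 and 9 are absolute, provided $x$ is large in terms of all the fixed parameters. For a random variable, $\|\cdot\|_k$ denotes the $L^k$ norm.

Let $L^{2/3}\le\log X\le3L/2$. Consider a subinterval of $(X,(1+\eta)X]$ of length at least $X^{0.9}$. Take the integers in it that lie in a given class modulo $W$ and have no prime factor in a given subset of $(w,X^{o(1)}]$. A *long variable* is an integer $u$ drawn from such a set with probability proportional to $1/u$.

Let $\nu_z(n)=\prod_{w<p\le z}(1-1/p)^{-1}$ if $2n+1$ has no prime factor in $(w,z]$, and $\nu_z(n)=0$ otherwise. Write $\nu=\nu_{X^{1/s}}$. Then
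$$
F(n)\le2s\,\nu(n)\qquad(X\le n\le X^{1+o(1)}). \tag{6}
$$

Call random integers $c,c'$ *separated* if $\Pr(c=c')\le L^{-100}$ and $\Pr(c\equiv c'\bmod p)\le4/p$ for $w<p\le L^2$. Suppose that $c,c'$ have no prime factor $\le L^2$, and that $c$ is an atom times a cofactor, the atom being independent of the cofactor and $c'$. Then $c,c'$ are separated, by the Brun–Titchmarsh inequality applied to the largest prime of the atom. The same holds with one of the $q_n$ in place of the atom, even when its residue modulo $W$ is given.

**Lemma 8.** *Let $u$ be a long variable, $z\in\{z^*,X^{1/s}\}$ and $k\le4$. Let $c_1,\dots,c_k\le X^{o(1)}$ be pairwise separated random positive integers, independent of $u$ and without prime factors $\le L^2$. Then*
$$
\Big|\mathbb E_u\prod_{i\le k}\nu_z(c_iu)-1\Big|\le\mathcal E(c_1,\dots,c_k),\qquad \|\mathcal E\|_6\ll e^{-s/2},
$$
*where $\mathcal E$ does not depend on the range of $u$.*

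*Proof.* Put $n=\prod c_i\prod_{i<j}(c_i-c_j)$. The event $n=0$ has probability $O(L^{-100})$, and on it we use the trivial bound $O(L^4)$. Otherwise apply Lemma 1. The normalized local factor is $1+O(p^{-2})$ when $p\nmid n$. It lies between $1-O(p^{-2})$ and $1+10/p$ when $p\mid n$. So we may take
$$
\mathcal E\ll e^{-s/2}\mathfrak S+\mathfrak S-1,\qquad \mathfrak S=\prod_{p\mid n,\ p>w}(1+10/p).
$$
Expanding according to the largest prime gives
$$
(\mathfrak S-1)^6\le\mathfrak S^6-1\ll\sum_{p\mid n,\ p>w}\frac{(\log p)^{60}}p .
$$
The $O(L)$ primes exceeding $L^2$ contribute $o(1)$. The expected contribution of the others is $O(\sum_{p>w}(\log p)^{60}p^{-2})$, which is small enough when $w$ is large. ∎

Theorem 1 concerns very small multipliers. The next lemma passes to multipliers of size up to $X^{o(1)}$.

**Lemma 9.** *Let $u$ be a long variable with no prime factor in $(R,2P]$. Let $g,g',g''\le X^{o(1)}$ be random positive integers with no prime factor $\le2P$. Form $c$ by multiplying $g$ by two atoms, $c'$ by multiplying $g'$ by two atoms, and $t$ by multiplying $g''u$ by $H-2$ atoms. Suppose that $u,g,g',g''$ and all these atoms are independent.*

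*Suppose also that $2ct+1$ and $2c't+1$ are always coprime to $W$, and that neither $gg''u$ nor $g'g''u$ takes any value $n$ with probability more than $L^{C/2}/n$. Then*
$$
|\mathbb EF(ct)-1|+\big\|\mathbb E_tF(ct)F(c't)-1\big\|_3\ll s^2e^{-s/80}.
$$

*Proof.* Put $F_0=F-1$, so that $|F_0|\ll s(\nu+1)$. Write
$$
c=\tilde ga_1,\qquad t=\tilde ua_2\cdots a_{H-1},
$$
where the $a_i$ are atoms, $\tilde u=g''u$, and $\tilde g$ is $g$ times an atom.

*Step 1.* Let $v=c\,\tilde u\,a_3\cdots a_{H-1}$ and let $a$ be a further atom. We claim that, for any $|\gamma_a|\le1$,
$$
\mathbb E_v\big(\mathbb E_a\gamma_aF_0(av)\big)^2\ll e^{-s/2}. \tag{7}
$$
We have $\Pr(v=n)\le L^{C/2+1}/n$ and $(\phi(W)/W)\Lambda^*(2av+1)=\nu_{z^*}(av)$. Apply Theorem 1 on each of $O(L)$ dyadic ranges, with $\gamma_a=0$ outside $\mathcal A'$. Prime powers are negligible, so we may replace $F$ by $\nu_{z^*}$ with mean square error $o(1)$. Expanding the square and using Lemma 8 gives (7).

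*Step 2.* Let $|\gamma(c)|\le1$ be real, and put $\psi(t)=\mathbb E_c\gamma(c)F_0(ct)$. We claim that
$$
\mathbb E\psi^2\ll s^2e^{-s/8}. \tag{8}
$$
Lemma 8 gives the weaker bound $\mathbb E\psi^2\ll s^2$. For fixed $a_1,\dots,a_{H-1}$, consider the kernels
$$
\Theta(\tilde g,\tilde u)=F_0(\tilde g\tilde ua_1\cdots a_{H-1}),\qquad \Phi(\tilde g,\tilde u)=\frac1{H-1}\sum_i\gamma(\tilde ga_i)\,\psi\Big(\tilde u\prod_{i'\ne i}a_{i'}\Big).
$$
The atoms are exchangeable, so $\mathbb E\psi^2=\mathbb E\,\Theta\Phi$.

Regard each kernel as an operator between the $L^2$ spaces of $\tilde g$ and $\tilde u$. Let $\|\cdot\|_{[k]}$ be the $\ell^k$ norm of its singular values. Hölder's inequality for these norms gives
$$
|\mathbb E_{\tilde g,\tilde u}\Theta\Phi|\le\|\Theta\|_{[4]}\|\Phi\|_{[4/3]}\le\|\Theta\|_{[4]}\|\Phi\|_{[1]}^{1/2}\|\Phi\|_{[2]}^{1/2}.
$$
Averaging over the atoms, we obtain
$$
\mathbb E\psi^2\le\big(\mathbb E\|\Theta\|_{[4]}^4\big)^{1/4}\big(\mathbb E\|\Phi\|_{[1]}\big)^{1/2}\big(\mathbb E\Phi^2\big)^{1/4}.
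$$

Now $\|\Theta\|_{[4]}^4=\mathbb E_{\tilde g_1,\tilde g_2}(\mathbb E_{\tilde u}\Theta(\tilde g_1,\tilde u)\Theta(\tilde g_2,\tilde u))^2$. Independent copies of $\tilde g$ are separated, so the mean of this is $O(s^4)$ by Lemma 8. As $\Phi$ is an average of kernels of rank one, $\mathbb E\|\Phi\|_{[1]}\le\|\psi\|_2\ll s$.

In $\mathbb E\Phi^2$, the diagonal terms contribute $O(s^2/H)$. Every other term has expectation
$$
\mathbb E_{\tilde g,t'}\big(\mathbb E_a\gamma(\tilde ga)\psi(at')\big)^2,\qquad t'=\tilde ua_3\cdots a_{H-1}.
$$
Insert the definition of $\psi$ and move its average over $c$ outside the square. By (7), the result is $O(e^{-s/2})$. This proves (8). Taking $\gamma=1$ proves the assertion about $\mathbb EF(ct)$.

*Step 3.* We use the densification argument of Conlon, Fox and Zhao [CFZ]. Choose signs $\gamma(c,c')$ so that
$$
\mathbb E_{c,c'}|\mathbb E_tF_0(ct)F(c't)|=\mathbb E_{c',t}F(c't)\psi_{c'}(t),\qquad \psi_{c'}(t)=\mathbb E_c\gamma(c,c')F_0(ct).
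$$
By (6) and Lemma 8, this is $\ll s\,(\mathbb E\,\nu(c't)\psi_{c'}(t)^2)^{1/2}$. If $\nu$ is replaced by 1, the last expectation is bounded by (8). The error in this replacement is
$$
\mathbb E_{c_1,c_2,t}F_0(c_1t)F_0(c_2t)\,\mathbb E_{c'}\gamma(c_1,c')\gamma(c_2,c')(\nu(c't)-1),
$$
where subscripts denote independent copies. By Cauchy's inequality and Lemma 8, its square is
$$
\ll s^4\,\mathbb E\big|\mathbb E_t(\nu(c_1t)+1)(\nu(c_2t)+1)(\nu(c_1't)-1)(\nu(c_2't)-1)\big|\ll s^4e^{-s/2}.
$$

Also $\mathbb E_{c'}|\mathbb E_tF_0(c't)|\ll se^{-s/16}$, by (8) with $c'$ in place of $c$. So $\mathbb E_tF(ct)F(c't)-1$ has $L^1$ norm $O(s^2e^{-s/16})$. Its $L^6$ norm is $O(s^2)$, by (6) and Lemma 8. The inequality $\|\cdot\|_3\le\|\cdot\|_1^{1/5}\|\cdot\|_6^{4/5}$ completes the proof. ∎

*Proof of Theorem 2.* Condition on the residues of the $q_n$ modulo $W$. By Lemma 1, uniformly in the choices that make up $d$, the event $m\in\mathcal I$ has probability $(1+o(1))\,4\log C_1/(3L)$. Write $(\rho-1)^2$ as the average of
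$$
\Big(\prod_jF(t_j(\pi,i))-1\Big)\Big(\prod_jF(t_j(\pi',i'))-1\Big) \tag{9}
$$
over $\pi,\pi'\in\Pi$ and $i,i'\le H$.

Suppose first that $i=i'$. Average over $u_l$ and then over the other $u_j$, cutting their ranges into short intervals. If $\pi^{-1}(j)\ne\pi'^{-1}(j)$, the two coefficients of $u_j$ are separated. Otherwise use $F(t_j)^2\ll F(t_j)\log y_j$. By (6), Lemma 8 and Hölder's inequality, the expectation of (9) given $m\in\mathcal I$ is
$$
\ll s^6\prod_{j:\ \pi^{-1}(j)=\pi'^{-1}(j)}\log y_j .
$$

Among all pairs of maps, a proportion $l^{-r}\le L^{-\beta}/\prod_{j=1}^l\log y_j$ are equal. Unequal maps can share a fibre only if $l=3$, and then they share just one. A given fibre is shared by a proportion $(5/9)^r\le L^{-1.3}$ of the pairs. Restricting to $\Pi$ multiplies these proportions by at most $W^6$. So the displayed product has mean $1+o(1)$, and the terms $i=i'$ contribute $O(s^6/H)$.

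Now suppose that $i\ne i'$. Let $g_{jj'}$ be the product of the $q_n$ with $\pi(n)=j$ and $\pi'(n)=j'$. A *box* is an event that confines each $g_{jj'}$ and each $u_j$ to an interval $((1+\eta)^n,(1+\eta)^{n+1}]$. Discard the boxes in which one of these intervals has probability less than $L^{-20}$. They have total probability $O(L^{-18})$, and (9) is $O(L^6)$, so this is harmless.

Condition on a remaining box that meets the event $m\in\mathcal I$. The variables stay independent, and each $u_j$ is a long variable. We have $t_j(\pi,i)=ct$ and $t_j(\pi',i')=c't$, where
$$
c=a_{j-1,i}a_{j,i'}\prod_{j'\ne j}g_{jj'},\qquad c'=a_{j-1,i'}a_{j,i}\prod_{j'\ne j}g_{j'j},\qquad t=u_jg_{jj}\prod_{i''\ne i,i'}a_{j,i''}.
$$
Before conditioning on the box, a product of $k$ of the $q_n$ takes a value $v$ with probability at most $k!(2W/\log L)^k/v\le(6W)^r/v$, and $\Pr(u_j=v)\le L/v$. So after conditioning, $u_jg_j(\pi)$ and $u_jg_j(\pi')$ each take a value $v$ with probability at most $L^{100}(6W)^{3\log L}/v$. Thus Lemma 9 applies if $C$ is large in terms of $W$.

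The $l$ variables $t$ are independent of each other and of all the $c,c'$. Average over them first, and then use Hölder's inequality. Each of the four nonnegative products obtained by expanding (9) then has expectation $1+O(s^2e^{-s/80})$ on the box.

On a box, $m$ varies by a factor $1+o(1)$. So the boxes that lie only partly in the event $m\in\mathcal I$ have total probability $o(1/L)$, and by the last estimate they contribute $o(1/L)$. Therefore
$$
\mathbb E\big((\rho-1)^2\mid m\in\mathcal I\big)\ll s^2e^{-s/80}+s^6/H,
$$
with an absolute implied constant. This is less than $\varepsilon$ for large $s$. ∎

## 5. A $k$-tuples result

Put
$$
\vartheta=\frac2{\log2}\log\frac{2}{e\log2}=0.1721\ldots.
$$

**Theorem 3.** *Let $k\ge1$, $C_0>1$ and $\varepsilon>0$, and let $x$ be sufficiently large in terms of these. Let $f_1,\dots,f_k$ be pairwise non-proportional integer polynomials of degree one, with $x/C_0\le f_i(n)\le C_0x$ for real $n\in[x,2x]$. Suppose that, for some integer $n_0$,*
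$$
f_i(n_0)\equiv0\pmod4,\qquad f_i(n_0)\not\equiv20\pmod{24}\qquad(1\le i\le k).
$$
*Let $k'$ be the number of $i$ for which $f_i(n_0)$ is $4\pmod8$ or $8\pmod{48}$. Then $f_1(n),\dots,f_k(n)$ are all totients for at least*
$$
x/(\log x)^{k+\vartheta k'+\varepsilon}
$$
*integers $n\in[x,2x]$.*

**Corollary.** *Every finite set of multiples of 4 that avoids the class $20\pmod{24}$ has infinitely many translates consisting of totients. Hence the totients contain arbitrarily long progressions with difference 8, and their upper Banach density is at least $5/24$. Every positive multiple of 4 is infinitely often a difference of two totients.*

For the first assertion use the forms $24n+h$, with $h$ in the given set. For a difference $h$, use whichever of $\{0,h\}$ and $\{4,h+4\}$ avoids $20\pmod{24}$.

Remark 1. The exponent $k$ in the case $k'=0$ cannot be lowered in Theorem 3. Take $f_i(n)=16(n+h_i)$ with $1\le h_i\le x$. By [E], the number of solutions has mean at most $x/(\log x)^{k-o(1)}$ over the shifts. So for almost all shifts it is $x/(\log x)^{k+o(1)}$. We do not prove an upper bound for an individual tuple.

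Remark 2. All but $O(\sqrt x)$ totients up to $x$ that are $2\pmod4$ have the form $p-1$. So a bound like that of Theorem 3 for $4n+2$ and $4n+6$ would give infinitely many pairs of primes differing by 4. The class $20\pmod{24}$ is excluded because $(p-1)(p'-1)\not\equiv2\pmod3$ for primes $p,p'>3$. A totient in this class therefore has no preimage exactly divisible by two such primes.

For the construction of Section 4, let $\mathcal S$ be the set of primes in $(R,y_{l-1}]$ and put $V=\prod_{p\in\mathcal S}(1-1/p)$. Then $d$ is the largest divisor of $m$ composed of primes in $\mathcal S$. For an integer $n\ne0$ whose largest such divisor is $d_0$, define
$$
\lambda(n)=d_0\Pr(d=d_0)/V,
$$
and put $\lambda(0)=0$. For $n\in\mathcal I$ with $n\equiv h\pmod W$, Lemma 1 gives
$$
\Pr(m=n)=(1+o(1))\frac{2W\lambda(n)}{3Ln}. \tag{10}
$$

**Lemma 10.** *We have $\lambda(n)\le L^{1+O(\beta)}$ if $l=3$, and $\lambda(n)\le L^{1+\vartheta+O(\beta)}$ if $l=2$.*

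*Proof.* The value of $d$ determines $u_1,\dots,u_{l-1}$. It determines the atoms up to a bounded number of choices, and the $q_n$ up to order. Each value $u$ of $u_j$ has probability at most $1/u$, and each value $a$ of an atom has probability $L^{o(1)}/a$. Hence, with $\varrho=r/\log L$,
$$
\lambda(n)\le L^{\alpha+O(\beta)}\frac{r!}{((\alpha-2\beta)\log L)^r}=L^{\alpha+\varrho\log(\varrho/(e\alpha))+O(\beta)}.
$$
If $l=3$, then $\varrho=3\alpha+O(\beta)$, and the exponent is $\alpha(3\log3-2)+O(\beta)=1+O(\beta)$. If $l=2$, then $\varrho=2/\log2+O(\beta)$, and the exponent is $1+\vartheta+O(\beta)$. ∎

We take $\beta$ small enough that $\lambda\le L^2$.

**Lemma 11.** *Let $n\le2k$, and let $\lambda_1,\dots,\lambda_n$ be weights of this kind, formed with the same $C$, which is large in terms of $k$. Let $\psi_1,\dots,\psi_n$ be pairwise non-proportional integer polynomials of degree one, with coefficients at most $x^2$ in absolute value. Suppose that no prime exceeding $R$ divides both coefficients of any $\psi_j$. Then, for every interval $\mathcal J$,*
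$$
\sum_{v\in\mathcal J}\prod_{j\le n}\lambda_j(\psi_j(v))=|\mathcal J|\big(1+O(L^{-100})\big)+O(x^{2/3}).
$$

*Proof.* We may suppose that $|\mathcal J|\ge x^{1/2}$. Call a prime $p>R$ *special* if it divides a leading coefficient or the resultant of two of the forms. There are $O(L)$ special primes.

Let $d_1,\dots,d_n$ be independent, with the distributions that define the weights. Call a tuple of their values *generic* if its members are pairwise coprime and free of special primes. Since $\Pr(p\mid d_j)\ll L/p$, the tuple is generic with probability $1-O(L^2/R)$.

Classify $v$ by the tuple of the $\mathcal S_j$-parts of the numbers $\psi_j(v)$. If this tuple is not generic, then some $\psi_j(v)$ is divisible by a special prime. These $v$ contribute $O(L^{4k+1}|\mathcal J|/R)$.

For a generic tuple, the conditions $d_j\mid\psi_j(v)$ define one class modulo $\prod d_j\le x^{o(1)}$. On this class no form $\psi_j/d_j$ vanishes identically modulo a prime exceeding $R$. Modulo all but $O(L)$ of these primes, the forms have one root each and the roots are distinct. By Lemma 1, the number of $v$ that give this tuple is
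$$
(1+O(L/R))\,|\mathcal J|\prod_jV_j/d_j .
$$
Multiply by the weights and sum over the generic tuples. ∎

*Proof of Theorem 3.* We may suppose that $0\le n_0<48$. Let $\sigma_i=2$ if $f_i(n_0)\equiv2\pmod3$, and $\sigma_i=1$ otherwise. The hypothesis says that $4\sigma_i\mid f_i(n_0)$. Let $l_i=3$ if $8\sigma_i\mid f_i(n_0)$, and $l_i=2$ otherwise. Exactly $k'$ of the $l_i$ equal 2.

Choose $\beta$ small in terms of $k,\varepsilon$, and $\varepsilon_1$ small in terms of $k,C_0$. Take $H$ and $w>C_0$ as in Theorem 2, with $\varepsilon_1$ in place of $\varepsilon$. Put $W_0=48\prod_{p\le w}p$ and write
$$
f_i(n_0+W_0v)=\sigma_i2^{l_i}m_i(v),\qquad m_i(v)=e_iv+h_i.
$$
The prime factors of $W_i=|e_i|$ are exactly the primes $\le w$. Also $W_i\ge W_0/16$ and $2^{l_i}h_i\not\equiv2\pmod3$. So the construction of Section 4 applies to $(l_i,W_i,h_i\bmod W_i)$. There are boundedly many possible triples, and we use one large $C$ for all of them. Let $\lambda_i$ be the resulting weights.

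Give each $v$ with $x\le n_0+W_0v\le2x$ the weight $\prod_j\lambda_j(m_j(v))$. By Lemma 11, the total weight is $(1+o(1))x/W_0$. All the values $m_j(v)$ lie in $\mathcal I$ if we take $C_1=17C_0$.

Fix $i$ and work with the $i$th construction. Put $\Delta_j=e_ih_j-e_jh_i$, which is nonzero for $j\ne i$, and
$$
\Psi(m)=\prod_{j\ne i}\lambda_j\Big(\frac{e_jm+\Delta_j}{e_i}\Big).
$$
Thus $\Psi(m_i(v))=\prod_{j\ne i}\lambda_j(m_j(v))$. If $f_i(n_0+W_0v)$ is not a totient, then (5) shows that $\rho=0$ whenever $m=m_i(v)$. By (10), the total weight of such $v$ is
$$
\ll_{C_0}\frac{xL}{W_0}\,\mathbb E\big(1_{\mathcal I}(m)\Psi(m)(\rho-1)^2\big). \tag{11}
$$

We claim that replacing $\Psi$ by 1 changes this expectation by $o(1/L)$. Expanding $(\rho-1)^2$ gives a linear combination of products $F_1F_2$, with coefficients of total absolute value at most 4. Here $F_1\ll L^4$ does not involve $u_l$, and $F_2\ll L^2$ does not involve $u_1$.

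Let $d'$ be obtained from $d$ by choosing $u_1$ afresh. Apply Cauchy's inequality, keeping the average over $u_1$ inside the square. Then use positivity to drop the sieve condition on $u_l$. This gives
$$
\big|\mathbb E\,1_{\mathcal I}(m)(\Psi(m)-1)F_1F_2\big|^2\ll L^{13}\,\mathbb E\Big|\sum_u\frac{(\Psi(du)-1)(\Psi(d'u)-1)}{u}\Big|, \tag{12}
$$
where $u$ runs over a class modulo $W_i$ subject to $du,d'u\in\mathcal I$.

The sum involves the $2k-2$ forms $(e_jdu+\Delta_j)/e_i$ and $(e_jd'u+\Delta_j)/e_i$, which have integer coefficients once the class of $u$ is parametrized. Two forms from the same list are not proportional, since the $f_j$ are not. Two from different lists are proportional only if $d'/d$ takes one of at most $k^2$ values. A prime exceeding $R$ divides one of the forms only if it divides $dd'$ and some $\Delta_j$.

These events have probability $O(L^2/R)$, and on them the sum is $O(L^{4k})$. Outside them, Lemma 11 and partial summation show that the four main terms cancel, and the sum is $O(L^{-100})$. So (12) is $O(L^{-80})$, which proves the claim.

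By Theorem 2, the quantity (11) is $O_{C_0}(\varepsilon_1x/W_0)$. Sum this over $i$. If $\varepsilon_1$ is small enough, the $v$ for which all $k$ values are totients have total weight at least $x/(2W_0)$. By Lemma 10, each has weight at most $L^{k+\vartheta k'+O(k\beta)}$. The theorem follows. ∎

**Question.** Can the class $20\pmod{24}$ be admitted in the Corollary? This would make Theorem A unconditional.
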